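\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{amsfonts}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{definition}[subsection]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\T{\mathbb{T}}
\newcommand\E{\mathbb{E}}
\newcommand\Prob{\mathbb{P}}
\newcommand\g{\mathfrak{g}}
\newcommand\SU{\operatorname{SU}}
\newcommand\SO{\operatorname{SO}}
\newcommand\U{\operatorname{U}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\rad{\operatorname{rad}}
\newcommand\eps{\varepsilon}

\begin{document}
\title[Small doubling in compact groups]{Small doubling in compact groups: the case of large rank}
\author{Claude}
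\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a compact connected Lie group with no proper closed subgroup of codimension less than $D$ obeys the Brunn--Minkowski inequality of a sphere of dimension $cD$, for sets of arbitrary measure. In particular, product-free subsets of $\SU_n(\C)$ have exponentially small measure, which answers a question of Gowers.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper is about sets of small doubling in compact groups. Its point of departure is the work of Breuillard and Green \cite{bg} on approximate subgroups of the unitary group, so we first recall that notion, which was introduced by Tao \cite{tao}. Unlike \cite{bg}, we allow infinite sets.

\begin{definition}[Approximate groups]
Let $K \geq 1$. A subset $A$ of a group is a $K$-approximate group if $1 \in A = A^{-1}$ and $A^2$ can be covered by at most $K$ left translates of $A$.
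\end{definition}

We are writing $AB = \{xy : x \in A, y \in B\}$ and $A^2 = AA$. Breuillard and Green showed that, for $K \geq 2$, a finite $K$-approximate subgroup of $\U_n(\C)$ lies in $n^{Cn^3}K^{Cn}$ cosets of an abelian subgroup. The finite sets which fail to grow are therefore accounted for by subgroups. If the same is true of sets of positive measure, then in a group of large rank these ought to grow very quickly, because squaring a thin neighbourhood of a subgroup of codimension $D$ multiplies its measure by about $2^D$. We shall prove a growth estimate of this kind in which the constants depend neither on the group nor on the measure of the set.

Let $G$ be a nontrivial compact connected Lie group with Haar probability measure $\mu$. The estimate takes its simplest form when subsets of $G$ are compared with spherical caps.

\begin{definition}[Radius]
For an integer $N \geq 1$ and $0 \leq r \leq \pi$, let
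\[ v_N(r) := \frac{\int_0^r \sin^{N-1} t \, dt}{\int_0^\pi \sin^{N-1} t \, dt} \]
be the normalised volume of a cap of radius $r$ in the sphere $S^N$. The $N$-radius of a measurable set $A \subseteq G$ is the number $\rad_N(A) \in [0,\pi]$ for which $v_N(\rad_N(A)) = \mu(A)$.
\end{definition}

Write $D = D(G)$ for the least codimension of a proper closed subgroup of $G$. For simple $G$ this is comparable to the rank. We can now state our main theorem.

\begin{theorem}\label{mainthm}
Suppose that $1 \leq N \leq \max(1, cD)$. Then all nonempty compact sets $A, B \subseteq G$ satisfy
\[ \rad_N(AB) \geq \min\big(\pi, \rad_N(A) + \rad_N(B)\big). \]
\end{theorem}

The constant $c > 0$ is absolute and effective. Apart from its value the theorem is best possible for every $G$, since neighbourhoods of a subgroup violate the inequality as soon as $N > D$. The first consequence is the growth estimate promised above.

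\begin{corollary}\label{doubling-cor}
Suppose that $A \subseteq G$ is compact and has positive measure. Then
\[ \mu(A^2) \geq \min\big( e^{cD}\mu(A),\, 1 - \tfrac12 e^{-cD} \big), \]
and $A^k = G$ whenever $k > \pi \mu(A)^{-C/D}$.
\end{corollary}

Thus if $K < e^{cD}$ then a compact $K$-approximate subgroup of $G$ is either null or of measure at least $1/2K$. The second consequence concerns \emph{product-free} sets, that is to say sets containing no solution to $xy = z$.

\begin{corollary}\label{gowers-cor}
Suppose that $A_1, A_2, A_3 \subseteq G$ each have measure at least $e^{-cD}$. Then $A_1A_2A_3 = G$. In particular, for $n \geq 2$, every measurable product-free subset of $\SU_n(\C)$ has measure at most $e^{-cn}$.
\end{corollary}

Gowers \cite{gowers} obtained the bound $n^{-1/3}$ for product-free subsets of $\SU_n(\C)$ and asked whether the truth is exponentially small. One cannot hope for more, since $\{g : \operatorname{Re} g_{11} < -1/2\}$ is product-free and has measure $(3/4)^{n + o(n)}$. The best previous bound of which we are aware is $\exp(-cn^{1/3})$, due to Ellis, Kindler, Lifshitz and Minzer \cite{eklm}. They prove that sets of this measure contain about the expected number of solutions to $xy = z$, and that for this stronger conclusion the exponent $1/3$ cannot be improved. Corollary \ref{gowers-cor} therefore finds solutions in a range where there is no such equidistribution.

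The case $N = 1$ of Theorem \ref{mainthm} is Kemperman's inequality $\mu(AB) \geq \min(1, \mu(A) + \mu(B))$, see \cite{kemperman}. Breuillard and Green conjectured that in $\SO_3(\R)$ the doubling of a set of small measure is at least $4 - o(1)$. This was proved by Jing, Tran and Zhang \cite{jtz}, and Machado \cite{machado} then established the sharp bound $\mu(A^2) \geq (2^D - \eps)\mu(A)$ in general, together with a Brunn--Minkowski inequality, provided that the measures are small enough in terms of $G$ and $\eps$. Much less was known uniformly in $G$. Jing and Tran \cite{jt} showed that in semisimple groups the factor $2$ coming from Kemperman's inequality can be increased by a small absolute constant, and \cite{eklm} contains growth estimates for sets whose measure is not too small in terms of the rank. Corollary \ref{doubling-cor} gives the correct order of the exponent for all groups and all measures at once. We do not determine the best value of $N$, however. When $D$ is small our theorem says no more than Kemperman's, and in particular we do not prove the strong form of the Breuillard--Green conjecture recorded in \cite{jtz}, which corresponds to $G = \SO_3(\R)$, $A = B$ and $N = 2$.

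The proof has two main ingredients. The first is that $1_A * 1_B$ has $cD$ derivatives in $L^2$, with good bounds, however rough $A$ and $B$ may be. All of these derivatives vanish outside $AB$. We join the complement of $AB$ to the region where $1_A * 1_B$ is large by a well spread family of short geodesics, and apply Taylor's theorem along each of them. This handles sets of measure at least $e^{-CD}$, and is already enough to answer Gowers's question. The second ingredient is that an open $e^{cD}$-approximate group must contain, in its fourth power, many of the involutions in every torus. A bound for characters then shows that such an approximate group cannot be smaller than $e^{-CD}$.

\emph{Notation.} We use $c$ and $C$ for positive absolute constants whose values may change from one occurrence to the next; those carrying a subscript are fixed. Norms and convolutions of functions on $G$ are taken with respect to $\mu$, and $\T$ is the group of complex numbers of modulus one.

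\section{On Gowers's theorem}\label{gowers-sec}

In this section and the next two, $G$ is a compact connected semisimple Lie group all of whose simple factors have rank at least $n \geq 2$, and
\[ m := \lfloor n/2 \rfloor. \]
We give the Lie algebra $\g$ the inner product equal to minus the Killing form, and $G$ the resulting bi-invariant metric. Let $(X_i)$ be an orthonormal basis of $\g$, regarded as left-invariant vector fields, and let $\Delta := -\sum_i X_i^2$. The irreducible representation of highest weight $\lambda$ has dimension $d_\lambda$ and character $\chi_\lambda$. We write $f_\lambda$ for the projection of $f \in L^2(G)$ to the span of its matrix coefficients. Then
\[ \Delta f_\lambda = \kappa_\lambda f_\lambda, \qquad \kappa_\lambda = \langle \lambda, \lambda + 2\rho \rangle, \]
where $\rho$ is half the sum of the positive roots and the inner product on weights comes from the Killing form.

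Gowers's argument rests on the inequality
\begin{equation}\label{quasi} \Vert (f * g)_\lambda \Vert_2^2 \leq d_\lambda^{-1} \Vert f_\lambda \Vert_2^2 \Vert g_\lambda \Vert_2^2, \end{equation}
which follows from Plancherel's formula and the submultiplicativity of the Hilbert--Schmidt norm. If $A$ is product-free and $d$ is the least dimension of a nontrivial representation, it gives
\[ 0 = \langle 1_A * 1_A, 1_A \rangle \geq \mu(A)^3 - d^{-1/2}\mu(A)^{3/2}, \]
and so $\mu(A) \leq d^{-1/3}$. Only the smallest $d_\lambda$ plays a part here. We will instead exploit the speed at which $d_\lambda$ grows.

\begin{lemma}[Dimensions and eigenvalues]\label{dim-lem}
For every $\lambda$ we have $d_\lambda \geq (1 + \kappa_\lambda/m)^m$.
\end{lemma}
\begin{proof}
Dimensions multiply and eigenvalues add over the simple factors, so we may suppose that $G$ is simple, of rank $\ell \geq 2m$, and that $\lambda \neq 0$. Let $\theta$ be the highest root, and put
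\[ t_\lambda := \langle \lambda, \theta \rangle, \qquad S_\lambda := \langle \lambda, 2\rho \rangle = \sum_{\alpha > 0} \langle \lambda, \alpha \rangle. \]
Each term of this sum lies in $[0, t_\lambda]$. By the definition of the Killing form,
\begin{equation}\label{killing} |\lambda|^2 = 2\sum_{\alpha > 0} \langle \lambda, \alpha \rangle^2, \end{equation}
and so $|\lambda|^2 \leq 2t_\lambda S_\lambda$. If $s_\theta$ is the reflection in $\theta$, then $\rho - s_\theta\rho = \langle \rho, \theta^\vee \rangle \theta$ is a sum of distinct positive roots. Moreover $\langle \rho, \theta^\vee \rangle \geq \ell$, because every simple coroot occurs in $\theta^\vee$. We conclude that
\begin{equation}\label{two-facts} \kappa_\lambda \leq S_\lambda(1 + 2t_\lambda) \qquad \mbox{and} \qquad S_\lambda \geq \ell t_\lambda. \end{equation}

The adjoint representation has eigenvalue $\langle \theta, \theta + 2\rho \rangle = 1$, so $\langle \rho, \alpha \rangle \leq 1/2$ for all positive roots $\alpha$. Set $M := S_\lambda/t_\lambda$. Weyl's dimension formula and the concavity of the logarithm give
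\[ d_\lambda = \prod_{\alpha > 0} \Big( 1 + \frac{\langle \lambda, \alpha \rangle}{\langle \rho, \alpha \rangle} \Big) \geq \prod_{\alpha > 0} \big(1 + 2\langle \lambda, \alpha \rangle\big) \geq (1 + 2t_\lambda)^M. \]
By \eqref{two-facts} we have $1 + 2\kappa_\lambda/M \leq (1 + 2t_\lambda)^2$ and $M/2 \geq m$. Hence $d_\lambda \geq (1 + 2\kappa_\lambda/M)^{M/2}$, and the lemma follows because $(1 + \kappa_\lambda/x)^x$ increases with $x$.
\end{proof}

For a smooth function $u$ on $G$, define
\[ |\nabla^m u| := \Big( \sum_{i_1, \dots, i_m} |X_{i_1} \cdots X_{i_m} u|^2 \Big)^{1/2}. \]
By the Cauchy--Schwarz inequality, for any $x \in G$ and $X \in \g$,
\begin{equation}\label{directional} \Big| \frac{d^m}{ds^m} u(x \exp sX) \Big| \leq |X|^m \, |\nabla^m u|(x \exp sX). \end{equation}

\begin{lemma}[Smoothness of convolutions]\label{smooth-lem}
Suppose that $f$ is smooth and that $g \in L^2(G)$. Then $\Vert \nabla^m (f * g) \Vert_2^2 \leq m^m \Vert f \Vert_2^2 \Vert g \Vert_2^2$.
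\end{lemma}
\begin{proof}
The $X_i$ are skew-adjoint and commute with $\Delta$, so $\Vert \nabla^m u \Vert_2^2 = \langle \Delta^m u, u \rangle$. Lemma \ref{dim-lem} shows that $\kappa_\lambda^m \leq m^m d_\lambda$. Therefore, by \eqref{quasi},
\[ \Vert \nabla^m (f * g) \Vert_2^2 = \sum_\lambda \kappa_\lambda^m \Vert (f*g)_\lambda \Vert_2^2 \leq m^m \sum_\lambda \Vert f_\lambda \Vert_2^2 \Vert g_\lambda \Vert_2^2 \leq m^m \Vert f \Vert_2^2 \Vert g \Vert_2^2. \qedhere \]
\end{proof}

\section{Products of large sets}\label{large-sec}

Our object here is to show that if multiplication by $B$ fails to enlarge some set by a factor exponential in $n$, then $B$ is very small.

\begin{proposition}\label{large-prop}
Let $A, B \subseteq G$ be compact sets of positive measures $a, b$, let $K > 1$, and suppose that $\mu(AB) \leq \min(Ka, 1 - a)$. Then
\[ b \leq \frac{8K^4}{K - 1} \Big( \frac{C_1 \log K}{m} \Big)^m. \]
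\end{proposition}

Fix $A$, $B$ and $K$ as in the statement, and observe that $a \leq 1/2$. The function $\phi := b^{-1} 1_A * 1_B$ is continuous, takes values in $[0,1]$ and has integral $a$. It vanishes on the open set $Z := G \setminus AB$. Put
\[ W := \{x : \phi(x) \geq 1/2K\}, \qquad w := \mu(W), \qquad p := 1 - 1/K. \]
Then $a \leq w + (Ka - w)/2K$, whence $w \geq Ka/(2K - 1)$. As $K^2 \geq 2K - 1$ and $W \subseteq AB$, we have
\begin{equation}\label{w-bounds} a/K \leq w \leq Ka. \end{equation}

Lemma \ref{smooth-lem} controls derivatives only on average, so we need many geodesics from $Z$ to $W$, and they must not bunch together. These are supplied by optimal transport; Appendix \ref{geometry-app} states the facts that we use. Such families of geodesics are a known route to first-order Poincar\'e inequalities, as in the work of Lott and Villani \cite{lott-villani}.

\begin{lemma}[Short geodesics]\label{geodesic-lem}
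There is a random geodesic $\gamma(s) = \gamma(0)\exp(sX)$, $0 \leq s \leq 1$, with the following properties.
\begin{enumerate}
\item[(i)] For each $s$, the law of $\gamma(s)$ has density at most $K/a$.
\item[(ii)] Almost surely $\gamma(1) \in W$, and $\Prob(\gamma(0) \in Z) \geq p$.
\item[(iii)] $\E|X|^2 \leq Cp\log K$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Case 1: $w > K^{-3}$.} By \eqref{w-bounds} we have $\mu(Z) \geq a > K^{-4}$. Since $a \leq 1/2$, this also shows that $p \geq 1 - 2^{-1/4}$. Take the geodesic from $Z$ to $W$ provided by Lemma \ref{transport}. Its densities are at most $\max(1/\mu(Z), 1/w) \leq K/a$, and
\[ \E|X|^2 \leq 8(2 + \sqrt{3})^2 \log K \leq Cp\log K. \]

\emph{Case 2: $w \leq K^{-3}$.} Let $\eta$ be the geodesic from $W$ to the whole of $G$ provided by Lemma \ref{transport}. The law of $\eta(t)$ has density at most $w^{t-1} \leq K/a$, and the mean square length of $\eta$ is at most $8\log(1/w)$. Define $\tau \in (0,1]$ by $w^\tau = K^{-3}$. Then
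\[ \Prob(\eta(\tau) \in AB) \leq Ka \cdot w^{\tau - 1} \leq 1/K. \]
Hence $\gamma(s) := \eta(\tau(1 - s))$ satisfies (i) and (ii), and
\[ \E|X|^2 \leq 8\tau^2 \log(1/w) = 24\tau \log K. \]
It remains to see that $\tau \leq Cp$. This is clear if $K \geq 3/2$, for then $p \geq 1/3$. If $K < 3/2$ then $w \leq Ka \leq 3/4$ and $\log K \leq 3p/2$, so $\tau = 3\log K/\log(1/w) \leq 16p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{large-prop}]
Take $\gamma$ as in the lemma. By Markov's inequality there is some $R$, with $R^2 \leq C\log K$, such that the event
\[ \mathcal{E} := \{ \gamma(0) \in Z \mbox{ and } |X| \leq R \} \]
has probability at least $p/2$.

Let $U_j$ be the closed ball of radius $1/j$ about the identity, let $\xi_j$ be a smooth probability density supported in $U_j$, and put $\phi_j := \xi_j * \phi$. These functions are smooth and tend uniformly to $\phi$. Lemma \ref{smooth-lem}, applied to $\xi_j * 1_A$ and $b^{-1}1_B$, gives
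\begin{equation}\label{sobolev} \Vert \nabla^m \phi_j \Vert_2^2 \leq m^m a/b. \end{equation}
Let $\mathcal{E}_j$ be the part of $\mathcal{E}$ on which $\gamma(0) \notin U_jAB$. Since $AB$ is compact, these events increase to $\mathcal{E}$.

On $\mathcal{E}_j$ the function $\phi_j$ vanishes identically near $\gamma(0)$, so its Taylor expansion along $\gamma$ consists of the remainder alone. By \eqref{directional},
\[ 1_{\mathcal{E}_j} \phi_j(\gamma(1)) \leq \frac{R^m}{(m-1)!} \int_0^1 (1 - s)^{m-1} |\nabla^m \phi_j|(\gamma(s)) \, ds. \]
For each $s$, property (i) and \eqref{sobolev} bound the mean square of $|\nabla^m\phi_j|(\gamma(s))$ by $m^m K/b$. Minkowski's inequality and the estimate $m! \geq (m/e)^m$ now yield
\[ \E\big( 1_{\mathcal{E}_j} \phi_j(\gamma(1))^2 \big) \leq \Big( \frac{R^m}{m!} \Big)^2 \frac{m^m K}{b} \leq \Big( \frac{e^2R^2}{m} \Big)^m \frac{K}{b}. \]
Since $\gamma(1) \in W$, the limit of the left-hand side as $j \rightarrow \infty$ is at least $p/8K^2$. Rearranging gives the result.
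\end{proof}

\emph{Remark.} If $A$ is compact and product-free, we may take $B = A$ and $K = 1/a$. This gives $a^4 \leq 16(C_1 \log(1/a)/m)^m$, which for large $m$ forces $a \leq e^{-cm}$. A reader interested only in Gowers's question may therefore stop here.

\section{Approximate subgroups of positive measure}\label{small-sec}

Proposition \ref{large-prop} says nothing about the doubling of sets whose measure is far below $e^{-n}$. Such sets will be dealt with by the following result.

\begin{proposition}\label{approx-prop}
Suppose that $n$ is sufficiently large and that $H \subseteq G$ is an open $K$-approximate group with $K \leq e^{c_1 n}$. Then $\mu(H) \geq e^{-Cn}$.
\end{proposition}

We begin by restricting $H$ to a torus. The first step of the next proof is the intersection argument of \cite[Lemma 3.3]{bg}. The second, in which small doubling is played off against dilation by $2$, has a well-known counterpart for subsets of $\mathbb{Z}^d$; see for instance \cite{gmt}.

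\begin{lemma}[Many involutions]\label{involution-lem}
Let $H \subseteq G$ be an open $K$-approximate group, and let $\iota : \T^m \rightarrow G$ be a continuous homomorphism. Then $\iota(\eps) \in H^4$ for at least $2^m/K^3$ of the points $\eps \in \{\pm 1\}^m$.
\end{lemma}
\begin{proof}
Put $P := \iota^{-1}(H^2)$ and $Q := \iota^{-1}(H^4)$, and write $|\cdot|$ for Haar measure on $\T^m$. The set $H^4$ is covered by at most $K^3$ sets $xH$. If $\iota(z)$ and $\iota(z')$ lie in the same one then $z^{-1}z' \in P$. Thus $Q$ is covered by at most $K^3$ translates of $P$, and $|Q| \leq K^3|P|$.

The map $z \mapsto z^2$ has Jacobian $2^m$ and sends $P$ into $Q$. Two points of $P$ with the same square differ by an element of $Q \cap \{\pm 1\}^m$. Consequently
\[ 2^m |P| \leq \#\big(Q \cap \{\pm 1\}^m\big) \, |Q|. \]
Since $P$ is open and nonempty we have $|P| > 0$, and the lemma follows.
\end{proof}

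On the other hand, the characters of $G$ are small at most involutions. The precise statement, which we prove in Appendix \ref{character-app}, is as follows.

\begin{lemma}[Characters at involutions]\label{character-lem}
If $n$ is sufficiently large, there is a continuous homomorphism $\iota : \T^m \rightarrow G$ such that
\[ 2^{-m} \sum_{\eps \in \{\pm 1\}^m} |\chi_\lambda(\iota(\eps))| \leq e^{-c_0 n} d_\lambda \qquad \mbox{whenever } \kappa_\lambda \geq n. \]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{approx-prop}]
Take $\iota$ from Lemma \ref{character-lem}, and let $g := x\iota(\eps)x^{-1}$, where $x \in G$ and $\eps \in \{\pm 1\}^m$ are uniform and independent. Lemma \ref{involution-lem} applies to every conjugate of $\iota$, so $g \in H^4$ with probability at least $K^{-3}$. When this happens, $H^5 \cap gH^5$ contains $gH$. Since $\mu(H^5) \leq K^4\mu(H)$, it follows that
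\begin{equation}\label{lower} \E \, \mu(H^5 \cap gH^5) \geq K^{-7}\mu(H^5). \end{equation}

The law of $g$ is invariant under conjugation. By Schur's lemma, averaging the translates of a function $f$ by $g$ multiplies each $f_\lambda$ by a scalar of modulus at most $\E|\chi_\lambda(g)|/d_\lambda$. Take $f$ to be the indicator function of $H^5$. Using Lemma \ref{character-lem} and then the hypercontractive estimate \eqref{hyper}, we find that
\[ \E \, \mu(H^5 \cap gH^5) \leq e^{-c_0n}\Vert f \Vert_2^2 + \sum_{\kappa_\lambda < n} \Vert f_\lambda \Vert_2^2 \leq e^{-c_0n}\mu(H^5) + 81^n \mu(H^5)^{3/2}. \]
If $c_1 = c_0/8$ and $n$ is large then $e^{-c_0n} \leq \frac12 K^{-7}$. Comparison with \eqref{lower} gives $\mu(H^5)^{1/2} \geq \frac12 K^{-7}81^{-n}$, and hence $\mu(H) \geq \frac14 K^{-18}81^{-2n} \geq e^{-Cn}$.
\end{proof}

To pass from approximate groups to arbitrary sets we use Tao's noncommutative version of the Balog--Szemer\'edi--Gowers theorem \cite[\S\S 4--5]{tao}. It is proved there for all unimodular locally compact groups, with absolute constants. We need only the following part of it.

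\begin{lemma}[Tao]\label{bsg}
Let $M \geq 2$, and let $E \subseteq G$ be a nonempty open set with $\Vert 1_E * 1_E \Vert_2^2 \geq \mu(E)^3/M$. Then there is an open $M^C$-approximate group $H \subseteq G$ with $\mu(H) \leq M^C\mu(E)$.
\end{lemma}

The sets in Theorem \ref{mainthm} may have very different sizes. We allow for this by running a random walk with steps in the smaller one, in the manner of the flattening argument of Bourgain and Gamburd \cite{bourgain-gamburd}.

\begin{proposition}\label{small-prop}
Suppose that $1 \leq N \leq c_2 n$ and $0 < \delta \leq 1$. Let $A, B \subseteq G$ be compact sets of positive measures $a, b$ such that $b \geq \delta^N a$ and $\mu(AB) \leq e^{N\delta}a$. Then $a \geq e^{-C_2n}$.
\end{proposition}
\begin{proof}
Let $\psi_k$ be the $k$-fold convolution power of $b^{-2}1_B * 1_{B^{-1}}$. This is a continuous, symmetric, positive definite probability density. Thus $h_k := \psi_k(1)$ is the maximum of $\psi_k$, and $\Vert \psi_k * \psi_k \Vert_2^2 = h_{4k}$. By the Cauchy--Schwarz inequality,
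\[ \langle 1_A * \psi_1, 1_A \rangle = \Vert b^{-1}1_A * 1_B \Vert_2^2 \geq a^2/\mu(AB) \geq e^{-N\delta}a. \]
Convolution on the right by $\psi_1$ is a positive semidefinite operator, so Jensen's inequality gives
\[ a^2 h_k \geq \langle 1_A * \psi_k, 1_A \rangle \geq e^{-kN\delta}a. \]
Let $j$ be the least positive integer with $4^j \geq 1/\delta$. Then $4^j \leq 4/\delta$, and therefore
\begin{equation}\label{h-lower} h_k \geq e^{-4N}/a \qquad \mbox{for } 1 \leq k \leq 4^j. \end{equation}
Also $h_1 = 1/b \leq 4^{jN}/a$. Setting $M := e^{6N}$, we deduce that $h_{4^j} \geq M^{-j}h_1$. So there is some $k \in \{1, 4, \dots, 4^{j-1}\}$ with $h_{4k} \geq h_k/M$.

Write $u := \psi_k$ and $h := h_k$, and consider the open set $E := \{u > h/16M\}$. It contains the identity, and $\mu(E) \leq 16M/h$. The function $u' := u1_{G \setminus E}$ satisfies $\Vert u' \Vert_2^2 \leq h/16M$, and pointwise
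\[ u * u \leq h^2 \, 1_E * 1_E + u' * u + u * u'. \]
Since $\Vert u \Vert_1 = 1$, it follows that
\[ h^2 \Vert 1_E * 1_E \Vert_2 \geq \sqrt{h/M} - 2\sqrt{h/16M} = \tfrac12\sqrt{h/M}, \]
and so $\Vert 1_E * 1_E \Vert_2^2 \geq 2^{-14}M^{-4}\mu(E)^3$. Lemma \ref{bsg} and \eqref{h-lower} produce an open $e^{CN}$-approximate group of measure at most $e^{CN}a$. If $c_2$ is small enough then $n \geq 1/c_2$ is large and Proposition \ref{approx-prop} applies to this approximate group. Hence $e^{CN}a \geq e^{-Cn}$, as required.
\end{proof}

\section{The Brunn--Minkowski inequality}

We return to an arbitrary nontrivial compact connected Lie group $G$, and assemble the results of the last two sections.

\begin{proof}[Proof of Theorem \ref{mainthm}]
For $N = 1$ this is Kemperman's theorem \cite{kemperman}, so suppose that $2 \leq N \leq cD$. Then $G$ has no quotient isomorphic to $\T$, and is therefore semisimple. Let $n$ be the least rank of a simple factor. We have $D \leq Cn$: the stabiliser of a line in the standard representation of a classical group of rank $n$ has codimension at most $4n$, while the exceptional groups have bounded dimension. By choosing $c$ small we may thus assume that $N \leq c_3 n$, where $c_3 \leq c_2$ is as small an absolute constant as we please. In particular $m = \lfloor n/2 \rfloor \geq \max(N + 1, n/3)$.

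Abbreviate $\rad_N$ to $\rad$, and note that complementary sets have radii adding up to $\pi$. Suppose that the theorem fails for a pair $A_1, A_2$. Both sets must have positive measure. We can choose a compact set $A_3$ of positive measure, disjoint from $(A_1A_2)^{-1}$, such that the radii $r_i := \rad(A_i)$ satisfy
\[ r_1 + r_2 + r_3 > \pi. \]
The condition $1 \notin A_1A_2A_3$ is unchanged if we permute the three sets cyclically, or if we invert them and reverse their order. We may therefore arrange that $r_2 \leq r_1 \leq r_3$. Having done so, put $A := A_1$, $B := A_2$ and $\delta := r_2/r_1 \in (0,1]$, and let $a, b$ be the measures of $A, B$. Then
\[ \mu(AB) \leq 1 - \mu(A_3) \leq 1 - a \qquad \mbox{and} \qquad r_1 \leq \rad(AB) \leq \pi - r_3 < (1 + \delta)r_1. \]
The ratio $v_N(r)/r^N$ is a constant multiple of $\int_0^1 (r^{-1}\sin rt)^{N-1} \, dt$, so it is nonincreasing on $(0,\pi]$. Hence
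\[ b \geq \delta^N a \qquad \mbox{and} \qquad \mu(AB) \leq (1 + \delta)^N a \leq e^{N\delta}a. \]

Proposition \ref{small-prop} now tells us that $b \geq \delta^N e^{-C_2n}$. Proposition \ref{large-prop} applies with $K = e^{N\delta}$, for which $K - 1 \geq \delta$, and it gives
\[ b \leq 8e^{4N}\delta^{m-1}(C_1N/m)^m. \]
Since $m - 1 \geq N$, the powers of $\delta$ may be discarded. If $3C_1c_3 \leq 1$ we are left with
\[ e^{-C_2n} \leq 8e^{4n}(3C_1c_3)^{n/3}, \]
and this is false when $c_3$ is small enough.
\end{proof}

For the corollaries, let $N$ be the largest integer allowed in Theorem \ref{mainthm}, so that $N \geq cD$ with a new value of $c$. The substitution $\sin t = y \sin r$ shows that
\begin{equation}\label{cap} v_N(r) \leq \tfrac12 \sin^N r \qquad \mbox{for } 0 \leq r \leq \pi/2. \end{equation}
We also remark that if nonempty compact sets $A_1, \dots, A_k$ have positive radii with sum greater than $\pi$, then their product is $G$. Indeed, repeated use of the theorem gives $\mu(A_1 \cdots A_{k-1}) + \mu(A_k) > 1$, so that $A_1 \cdots A_{k-1}$ meets $gA_k^{-1}$ for every $g \in G$.

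\begin{proof}[Proof of Corollary \ref{doubling-cor}]
Let $r := \rad_N(A)$. If $r \leq 3\pi/10$, the identity $\sin 2t = 2 \sin t \cos t$ gives
\[ \mu(A^2) \geq v_N(2r) \geq 2(2\cos r)^{N-1}v_N(r) \geq (1.17)^N\mu(A). \]
If $r > 3\pi/10$ then $1 - \mu(A^2) \leq v_N(2\pi/5) \leq \frac12 (0.96)^N$, by \eqref{cap}. This proves the first assertion. For the second, \eqref{cap} implies that $r \geq \mu(A)^{1/N}$, and $A^k = G$ as soon as $kr > \pi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gowers-cor}]
By \eqref{cap}, a set of measure at least $(3/4)^{N/2}$ contains a compact set of radius greater than $\pi/3$. This gives the first assertion. If $A$ is product-free then $1 \notin AAA^{-1}$, and so $\mu(A) < e^{-cD}$. Finally, $\SU_n(\C)$ acts isometrically and with finite kernel on a connected manifold of dimension $D$. Hence $n^2 - 1 \leq D(D+1)/2$, which implies that $D \geq n$.
\end{proof}

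\emph{Remark.} Let $L \leq G$ be a closed subgroup of codimension $D$, and let $L_\eps$ be its closed $\eps$-neighbourhood in a bi-invariant metric. Then $L_\eps^2 \subseteq L_{2\eps}$, and $\rad_N(L_\eps)$ is asymptotic to a constant multiple of $\eps^{D/N}$ as $\eps \rightarrow 0$. The inequality of Theorem \ref{mainthm} can therefore hold only if $N \leq D$, as we asserted in the introduction.

\appendix

\section{Standard facts from Riemannian geometry}\label{geometry-app}

Let $G$ be a compact connected semisimple Lie group, with the metric of \S \ref{gowers-sec}. Its geodesics are the curves $s \mapsto x\exp(sX)$, and its Ricci curvature is identically $1/4$. The following two lemmas hold on any compact connected Riemannian manifold with Ricci curvature at least $1/4$, equipped with its normalised volume.

\begin{lemma}[Optimal transport]\label{transport}
Let $E_0, E_1 \subseteq G$ have positive measure. There is a random geodesic $\eta : [0,1] \rightarrow G$ such that $\eta(0)$ is uniform on $E_0$, $\eta(1)$ is uniform on $E_1$, and the law of $\eta(t)$ has density at most $\mu(E_0)^{t-1}\mu(E_1)^{-t}$. Its length $|\eta|$ satisfies
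\[ (\E|\eta|^2)^{1/2} \leq \sqrt{8\log(1/\mu(E_0))} + \sqrt{8\log(1/\mu(E_1))}. \]
\end{lemma}

Here $\eta$ is given by the optimal transport between the two uniform measures for the quadratic cost. The Jacobian inequality of Cordero-Erausquin, McCann and Schmuckenschl\"ager \cite{cms} shows that, in nonnegative Ricci curvature, the densities $f_t$ of $\eta(t)$ satisfy $f_t(\eta(t)) \leq f_0(\eta(0))^{1-t}f_1(\eta(1))^t$ almost surely; see also \cite[Chapter 19]{villani}. The bound on the length follows from the triangle inequality for the Wasserstein distance and Talagrand's inequality $W_2(f\mu, \mu)^2 \leq 8\int f \log f \, d\mu$, which in this setting is due to Otto and Villani \cite{otto-villani}.

The second lemma collects consequences of the Bakry--\'Emery criterion, all of which may be found in \cite[Chapters 4 and 5]{bgl}.

\begin{lemma}[Concentration and hypercontractivity]\label{concentration}
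If $F : G \rightarrow \R$ is $L$-Lipschitz, then $F$ has variance at most $4L^2$, and
\[ \mu\{F \leq \E F - y\} \leq \exp(-y^2/8L^2) \qquad \mbox{for } y \geq 0. \]
Furthermore $\Vert e^{-t\Delta}f \Vert_2 \leq \Vert f \Vert_{1 + e^{-t/2}}$ for all $f \in L^2(G)$ and $t \geq 0$.
\end{lemma}

Taking $e^{t/2} = 3$ in the last assertion, we obtain
\begin{equation}\label{hyper} \sum_{\kappa_\lambda < n} \Vert f_\lambda \Vert_2^2 \leq e^{2tn} \Vert e^{-t\Delta}f \Vert_2^2 \leq 81^n \Vert f \Vert_{4/3}^2. \end{equation}
Hypercontractivity of this kind was brought to bear on product sets in \cite{eklm}.

\section{Characters at involutions}\label{character-app}

In this appendix we prove Lemma \ref{character-lem}. Character bounds of a related type for the unitary groups have been obtained by Avni, Glazer and Larsen \cite{agl}; the argument below does not use them.

Until the final proof, $G$ is simple and simply connected. We identify weights with elements of $i\g$ by means of the Killing form, which is positive definite there, and we keep the notation $t_\lambda$, $S_\lambda$ from the proof of Lemma \ref{dim-lem}. Let $v_\lambda$ be a unit highest weight vector in the unitary representation of highest weight $\lambda$. Schur's lemma gives the familiar formula
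\begin{equation}\label{coherent} \frac{\chi_\lambda(g)}{d_\lambda} = \int_G \langle x^{-1}gx \, v_\lambda, v_\lambda \rangle \, d\mu(x), \end{equation}
and we begin by estimating the integrand.

\begin{lemma}\label{overlap-lem}
For each dominant weight $\omega \neq 0$ and each $g \in G$,
\[ |\langle gv_\omega, v_\omega \rangle| \leq \exp\big( -|\Ad(g)\omega - \omega|^2/4t_\omega \big). \]
\end{lemma}
\begin{proof}
Write $v := v_\omega$. Choose root vectors $E_{\pm\alpha}$ which are adjoint to one another and have Killing pairing $1$. For $\alpha > 0$ we then have $E_\alpha v = 0$ and $\Vert E_{-\alpha}v \Vert^2 = \langle \omega, \alpha \rangle$. Any $Y \in i\g$ acts as a Hermitian operator, and may be written as
\[ Y = Y_0 + \sum_{\alpha > 0} (y_\alpha E_\alpha + \overline{y}_\alpha E_{-\alpha}), \qquad |Y|^2 = |Y_0|^2 + 2\sum_{\alpha > 0}|y_\alpha|^2, \]
with $Y_0$ in the Cartan subalgebra. Hence $\langle Yv, v \rangle = \langle \omega, Y \rangle$, and
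\begin{equation}\label{variance} \Vert Yv \Vert^2 - \langle Yv, v \rangle^2 = \sum_{\alpha > 0} |y_\alpha|^2 \langle \omega, \alpha \rangle \leq \tfrac12 t_\omega |Y|^2. \end{equation}
The same upper bound holds with $v$ replaced by any vector in the orbit $Gv$.

By the Iwasawa decomposition of the complexification of $G$, the vector $e^{sY}gv$ is a multiple of a vector in $Gv$. The second derivative of $s \mapsto \log\Vert e^{sY}gv \Vert$ is twice the left-hand side of \eqref{variance} evaluated at that unit vector, and so it is at most $t_\omega|Y|^2$. Therefore
\[ \log\Vert e^Ygv \Vert \leq \langle \Ad(g)\omega, Y \rangle + \tfrac12 t_\omega|Y|^2. \]
Using this twice, we get
\[ |\langle gv, v \rangle| \leq \Vert e^Ygv \Vert \, \Vert e^{-Y}v \Vert \leq \exp\big( \langle \Ad(g)\omega - \omega, Y \rangle + t_\omega|Y|^2 \big). \]
Now take $Y = (\omega - \Ad(g)\omega)/2t_\omega$.
\end{proof}

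\begin{lemma}\label{simple-character}
Suppose that $n$ is sufficiently large, that $G$ has rank $\ell \geq n$, and that $\Ad(g)$ has the eigenvalue $-1$ with multiplicity at least $\ell^2/32$. Then, for every $\lambda$,
\[ |\chi_\lambda(g)| \leq e^{-c\min(\kappa_\lambda, n)} d_\lambda. \]
\end{lemma}
\begin{proof}
Since $\ell$ is large, $G$ is classical. From the tables in \cite{bourbaki} we have $\dim G \leq 3\ell^2$ and $1/2\ell \leq |\theta|^2 \leq 1/\ell$; every root has $|\alpha|^2 \geq |\theta|^2/2$; and $\langle \omega, \theta^\vee \rangle \in \{1,2\}$ for every fundamental weight $\omega$. It follows that $1/4\ell \leq t_\omega \leq 1/\ell$, and that for $\alpha > 0$ the number $\langle \omega, \alpha \rangle$ is either zero or at least $1/8\ell$. So, by \eqref{two-facts} and \eqref{killing},
\begin{equation}\label{fundamental} S_\omega \geq \frac14 \qquad \mbox{and} \qquad |\omega|^2 \geq \frac{S_\omega}{4\ell} \geq \frac{1}{16\ell}. \end{equation}

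For each fundamental weight $\omega$, consider the function
\[ F_\omega(x) := |\Ad(x^{-1}gx)\omega - \omega| = |(\Ad(g) - 1)\Ad(x)\omega|. \]
Since $|[X, \omega]| \leq t_\omega|X|$ for $X \in \g$, it is $(2/\ell)$-Lipschitz. Since the adjoint representation is irreducible,
\[ \E F_\omega^2 = \frac{\Vert \Ad(g) - 1 \Vert_{\mathrm{HS}}^2}{\dim G} |\omega|^2 \geq \frac{|\omega|^2}{24}. \]
By Lemma \ref{concentration} the variance of $F_\omega$ is at most $16/\ell^2$, so \eqref{fundamental} shows that $\E F_\omega \geq |\omega|/5$ when $\ell$ is large. The same lemma then shows that $F_\omega \geq |\omega|/10$ outside a set of measure $e^{-c\ell}$. There are $\ell$ fundamental weights, so outside a set of measure $e^{-cn}$ this holds for all of them.

Write $\lambda = \sum_\omega k_\omega\omega$, where we may suppose that $\lambda \neq 0$. The vector $v_\lambda$ can be realised as $\bigotimes_\omega v_\omega^{\otimes k_\omega}$. For $x$ outside the exceptional set, Lemma \ref{overlap-lem} and \eqref{fundamental} therefore give
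\[ |\langle x^{-1}gx \, v_\lambda, v_\lambda \rangle| \leq \exp\Big( -\frac{\ell}{400}\sum_\omega k_\omega|\omega|^2 \Big) \leq \exp(-S_\lambda/1600). \]
Put $y := \min(S_\lambda, n)$, so that $1/4 \leq y \leq n$. By \eqref{coherent} there is an absolute constant $c_4 > 0$ such that, for large $n$,
\[ |\chi_\lambda(g)|/d_\lambda \leq e^{-c_4y} + e^{-c_4n} \leq e^{-c_4y/2}\big( e^{-c_4/8} + e^{-c_4n/2} \big) \leq e^{-c_4y/2}. \]
Finally, if $S_\lambda \leq n$ then \eqref{two-facts} gives $t_\lambda \leq 1$ and $\kappa_\lambda \leq 3S_\lambda$. Thus $y \geq \frac13\min(\kappa_\lambda, n)$ in all cases.
\end{proof}

\begin{proof}[Proof of Lemma \ref{character-lem}]
We may replace $G$ by its universal cover, which is a product of simple groups, and define $\iota$ one factor at a time. Consider a factor of rank $\ell \geq n$. It is classical, so its Dynkin diagram contains one of type $A_{\ell-1}$, and it receives a homomorphism from $\SU_\ell(\C)$ with finite kernel. Put $q := \lfloor \ell/2m \rfloor$, so that $\ell/2 \leq 2mq \leq \ell$. Send $(z_1, \dots, z_m) \in \T^m$ to the image of the diagonal matrix in which each of $z_1, z_1^{-1}, \dots, z_m, z_m^{-1}$ occupies $q$ places, the remaining entries being $1$.

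Call $\eps \in \{\pm 1\}^m$ \emph{balanced} if each sign occurs at least $m/4$ times. In that case both $1$ and $-1$ occur at least $\ell/8$ times in the diagonal matrix, so its adjoint action on $\mathfrak{su}_\ell$ has the eigenvalue $-1$ with multiplicity at least $2(\ell/8)^2 = \ell^2/32$. Thus Lemma \ref{simple-character} applies in every factor. Normalised characters multiply and eigenvalues add over the factors, and so
\[ |\chi_\lambda(\iota(\eps))| \leq e^{-c\min(\kappa_\lambda, n)}d_\lambda \]
for all balanced $\eps$. By Hoeffding's inequality the proportion of $\eps$ which are not balanced is at most $2e^{-m/8}$, and for these we use the trivial bound $|\chi_\lambda| \leq d_\lambda$. The lemma follows.
\end{proof}

\end{document}
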